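\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\AG}{\mathrm{AG}(3,2)}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Lehman Matrices and Seymour's 1-Flowing Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A matroid is called \emph{$1$-flowing} if the fractional max-flow min-cut theorem holds at each of its elements. In 1981, Seymour conjectured that a matroid is $1$-flowing if and only if it has no minor isomorphic to $U_{2,4}$, $\AG$, $T_{11}$ or $T_{11}^*$. In this paper we prove this conjecture. By a theorem of Lehman, a minimal counterexample yields square $(0,1)$-matrices with $AB^T=J+kI$. Three suitable rows of $A$ cut the rows of $B$ in a system of triples, and the non-singularity of $B$ over the reals makes this system rigid. We classify the rigid triple systems that avoid Seymour's matroids, and then apply the classification to the counterexample and to its dual. We also construct an infinite family of Lehman matrices with $k>1$ that are not incidence matrices of projective planes, answering a question of Cornu\'ejols, Guenin and Tun\c{c}el.
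\end{abstract}

\section{Introduction}

This paper uses Lehman matrices to determine which matroids satisfy the fractional max-flow min-cut theorem. We begin with the matrices.

\begin{definition}
Two $n\times n$ $(0,1)$-matrices $A$ and $B$ form a \emph{Lehman pair} if $AB^T=J+kI$, where $k$ is a positive integer and $J$ is the all-ones matrix. Each of them is then a \emph{Lehman matrix}.
\end{definition}

These are the positive Lehman pairs of Mayhew, Pivotto and Royle \cite{MPR}. We index the columns by a set $V$, and regard the rows $A_1,\ldots,A_n$ and $B_1,\ldots,B_n$ as subsets of $V$. Such pairs matter because Lehman \cite{Leh} found one inside every non-degenerate minimally nonideal clutter. The next two subsections describe the conjecture that we prove and the part that Lehman pairs play in its proof.

\subsection{Flows in Matroids}

Let $t$ be an element of a matroid $M$, and give every other element a non-negative integer capacity. A \emph{flow} assigns non-negative real values to the circuits containing $t$, so that the total through each other element is at most its capacity. The total value of a flow is at most the capacity of $D-\{t\}$ for every cocircuit $D$ containing $t$. We say that $M$ is \emph{$t$-flowing} if the least of these bounds is attained for all capacities, and \emph{$1$-flowing} if it is $t$-flowing for every $t$. For graphic matroids this is the usual max-flow min-cut theorem.

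Seymour \cite{Sey81} showed that the class of $1$-flowing matroids is closed under minors, and found four excluded minors. These are $U_{2,4}$, the binary affine geometry $\AG$, the matroid $T_{11}$ represented by the vectors of weight three or five in $\F_2^5$, and its dual $T_{11}^*$. His \emph{$1$-flowing conjecture} says that there are no others. Our main result confirms it.

\begin{theorem}\label{main}
A matroid is $1$-flowing if and only if it has no minor isomorphic to $U_{2,4}$, $\AG$, $T_{11}$ or $T_{11}^*$.
\end{theorem}

Most previous work is phrased in terms of clutters. The \emph{port} of $M$ at $t$ is the clutter of sets $C-\{t\}$, where $C$ is a circuit containing $t$, and a port of a binary matroid is a \emph{binary clutter}. A clutter is \emph{ideal} if the polyhedron defined by $x\ge 0$ and by $x(C)\geq 1$ for all its members $C$ is integral. By linear programming duality, $M$ is $t$-flowing precisely when its port at $t$ is ideal. The lines of the Fano plane form a port of $\AG$, the odd circuits of $K_5$ form a port of $T_{11}$, and the complements of the cuts of $K_5$ give a port of $T_{11}^*$. Seymour also made the stronger \emph{$f$-flowing conjecture}, that every nonideal binary clutter has one of these three clutters as a minor. That statement prescribes the position of $t$ in the excluded minor, and we do not prove it.

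Seymour \cite{Sey77} characterised the binary clutters for which the flow can always be chosen integral, and Edmonds and Johnson \cite{EJ} showed that the clutters of $T$-joins and $T$-cuts are ideal. Guenin \cite{Gue} proved the $f$-flowing conjecture for the odd circuits of signed graphs, and Schrijver \cite{Sch} gave a short proof of this result. Cornu\'ejols and Guenin \cite{CG} obtained connectivity restrictions on a minimal counterexample. Abdi and Guenin showed that a minimal counterexample has no member of size three \cite{AG1}, and that it or its blocker has a minor called the two-point Fano \cite{AG2}. In another direction, Grace and van Zwam \cite{GvZ} deduced from a structure theorem announced by Geelen, Gerards and Whittle that sufficiently large and highly connected simple $1$-flowing matroids are graphic or cographic.

\subsection{Lehman Pairs in Binary Matroids}

A \emph{cycle} of a binary matroid is a disjoint union of circuits, and a \emph{cocycle} is a cycle of the dual. We say that a binary matroid on $V\cup\{t\}$ \emph{carries} the Lehman pair $(A,B)$ if every $A_i\cup\{t\}$ is a cycle and every $B_i\cup\{t\}$ is a cocycle. Lehman's theorem reduces Theorem~\ref{main} to the following statement, in which flows no longer appear.

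\begin{theorem}\label{carry}
Every binary matroid that carries a Lehman pair has a minor isomorphic to $\AG$, $T_{11}$ or $T_{11}^*$.
\end{theorem}

Like the proofs in \cite{Gue,Sch,AG1,AG2}, ours starts with three rows of $A$ and the corresponding rows of $B$, all passing through one element. The three ears that we eventually attach to these rows are analogues of the three connecting paths in Schrijver's proof. In a general binary matroid, the difficulty is that the union of the three rows of $A$ may contain many unwanted cycles. The new step is to control these cycles by using \emph{all the other rows} of $B$. They meet the union in so many triples that its cycle space can be determined completely. The proof uses neither matroid structure theory nor a computer.

A pair carried by a binary matroid has $k$ even, and so one might hope to prove Theorem~\ref{carry} by listing the Lehman matrices with $k>1$. Projective planes provide the only infinite family of these recorded in \cite{CGT,MPR}. Cornu\'ejols, Guenin and Tun\c{c}el \cite{CGT} asked whether there are others, and the question is repeated in \cite{MPR}. We give a short construction of another family.

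The rest of the paper is arranged as follows. Section~\ref{prelims} collects the background and reduces Theorem~\ref{main} to Theorem~\ref{carry}. Section~\ref{triples} classifies rigid triple systems. Section~\ref{ears} applies the classification to a Lehman pair, and Section~\ref{finish} completes the proof. Section~\ref{biaffine} gives the new Lehman matrices, and Section~\ref{open} lists some open problems.

\section{Preliminaries}\label{prelims}

In this section we state the two results on Lehman pairs that we need, and give two ways of recognising the excluded minors. We refer to Oxley \cite{Oxl} for matroids and to Cornu\'ejols \cite{Cor} for clutters.

\begin{theorem}[Bridges and Ryser \cite{BR}]\label{BR}
If $(A,B)$ is a Lehman pair, then $B^TA=J+kI$. Moreover, there are integers $r$ and $s$ with $rs=n+k$ such that all row and column sums of $A$ equal $r$, and all those of $B$ equal $s$.
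\end{theorem}

We say that the pair has \emph{type} $(n,r,s)$. Both matrices are non-singular over $\mathbb{R}$, because $J+kI$ is. A clutter is \emph{minimally nonideal} if it is not ideal but all its proper minors are. The \emph{blocker} of a clutter consists of the minimal sets meeting all its members. A \emph{degenerate projective plane} is a clutter with members $\{1,\ldots,j\},\{0,1\},\ldots,\{0,j\}$, where $j\geq 2$.

\begin{theorem}[Lehman \cite{Leh}]\label{Lehman}
If a minimally nonideal clutter is not a degenerate projective plane, then its smallest members and the smallest members of its blocker, suitably ordered, are the rows of a Lehman pair.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} from Theorem~\ref{carry}]
The forward implication is due to Seymour \cite{Sey81}. Conversely, suppose that $M$ is not $1$-flowing and has no $U_{2,4}$-minor. Then $M$ is binary, and some port of $M$ has a minimally nonideal minor. This minor is the port of a minor $M'$ of $M$ at an element $t$, and its blocker is the port of $(M')^*$ at $t$. Circuits and cocircuits of $M'$ meet evenly, so members of these two ports meet oddly. A degenerate projective plane is its own blocker and has a member of size two, so it does not have this property. By Theorem~\ref{Lehman}, the matroid $M'$ carries a Lehman pair, and Theorem~\ref{carry} applies.
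\end{proof}

Let $\cM$ be the class of binary matroids with no minor isomorphic to $\AG$, $T_{11}$ or $T_{11}^*$. It is closed under minors and, as $\AG$ is self-dual, under duality.

The cycles and the cocycles of a binary matroid $M$ are orthogonal complements over $\F_2$, and we write symmetric difference as a sum. The cycles of $M/X$ are the sets $C-X$, where $C$ is a cycle of $M$. A matrix whose rows span the cycle space of $M$ represents $M^*$. When a matroid is represented by vectors, we use the same symbol for an element and its vector. \emph{Contracting} some elements then means passing to the quotient by their span, and we write $\equiv$ for equality in the quotient.

A \emph{plane} is a coset of a $2$-dimensional subspace $L$, other than $L$ itself. Thus it consists of four distinct non-zero vectors with sum zero. Two planes are \emph{parallel} if they are distinct cosets of the same subspace.

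\begin{lemma}\label{tests}
A binary representation of a matroid in $\cM$ contains neither
\begin{enumerate}[label=\textup{(\roman*)}]
\item two parallel planes, nor
\item eleven distinct vectors in a $5$-dimensional space, on all of which some linear functional takes the value $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two parallel planes form the complement of a hyperplane in a $4$-dimensional space, and this is $\AG$. In (ii), the functional takes the value $1$ on exactly five further vectors. If these five are independent, then in the basis that they form, the eleven vectors are those of weight three or five. This is $T_{11}$. Otherwise the five lie in a hyperplane. Eight of the sixteen vectors with value $1$ lie outside this hyperplane, and they form $\AG$.
\end{proof}

\section{Rigid triple systems}\label{triples}

In this section we study the configuration that three rows of $A$ will produce in the dual matroid. Lehman pairs play no part until Section~\ref{ears}.

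\begin{definition}
A \emph{triple system} consists of three finite sets $\sA,\sB,\sC$ and a vector $t$ in a binary vector space, such that some linear map $\pi$ to $\F_2^3$ sends the members of $\sA$, $\sB$, $\sC$ to $100$, $010$, $001$ respectively, and sends $t$ to $111$. The three sets are the \emph{parts}, and their members are the \emph{points}. A \emph{triple} is a set of three points with sum $t$, and we require that there is at least one. A \emph{weighting} is a real function on the points that sums to zero on every triple. The system is \emph{rigid} if every weighting is constant on each part.
\end{definition}

A triple has one point in each part, and is determined by any two of its points. The \emph{degree} of a point is the number of triples containing it. A point $u$ \emph{sees} a point $x$ if they lie in a common triple, that is, if $u+x+t$ is a point. A vector is \emph{odd} or \emph{even} according to the weight of its image under $\pi$. The points and $t$ are all odd, and this supplies the functional whenever we use Lemma~\ref{tests}(ii) in this section. The \emph{matroid} of the system is the one represented by the points together with $t$.

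A \emph{book with $m$ pages} is a triple system of the form
\[
\sA=a_0+D,\qquad \sB=b_0+D,\qquad \sC=c_0+D,\qquad t=a_0+b_0+c_0,
\]
where $D=\{0,v_1,\ldots,v_m\}$, the vectors $v_1,\ldots,v_m$ are linearly independent, and $m\geq 0$. As the $v_i$ lie in the kernel of $\pi$, the vectors $a_0,b_0,c_0,v_1,\ldots,v_m$ are also independent.

\begin{theorem}\label{book}
Every rigid triple system whose matroid is in $\cM$ is a book.
\end{theorem}

For the rest of this section we fix a rigid triple system whose matroid is in $\cM$. All statements remain true when the parts are permuted.

\subsection{Planes and Blocks}

Most of our excluded minors come from the following lemma.

\begin{lemma}\label{cover}
Let $\Pi$ be a plane consisting of points, and let $H$ be the span of $\Pi\cup\{t\}$. Let $U$ be a set of points such that no sum of one, two or three distinct members of $U$ lies in $H$. Then some point of $\Pi$ is not seen by any point of $U$.
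\end{lemma}

\begin{proof}
The plane $\Pi$ meets each part evenly, so it misses a part, and hence $t$ is not in its span. Therefore $\Pi$ and $\Pi+t$ are parallel planes. Suppose that every point of $\Pi$ is seen, and take $U$ minimal with this property, so that $|U|\le 4$. If $u$ sees $x$, then contracting $u$ turns the point $u+x+t$ into $x+t$. So if the span of $U$ meets $H$ only in $0$, then contracting $U$ produces both $\Pi$ and $\Pi+t$, contrary to Lemma~\ref{tests}.

Otherwise $U$ has four members, each seeing its own point of $\Pi$, and their only dependency modulo $H$ is that their sum lies in $H$. This sum is even, and the even vectors of $H$ are spanned by the vectors $x+t$ with $x\in\Pi$. If $u$ sees $x$, then we may replace $u$ by $u+x+t$, which also sees $x$ and is congruent to $u$ modulo $H$. After suitable replacements the sum of $U$ is zero, and we are in the previous case.
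\end{proof}

\begin{lemma}\label{sidon}
If every point has degree at least two, then no part contains a plane.
\end{lemma}

\begin{proof}
Suppose that $\Pi\subseteq\sC$ is a plane, and define $H$ as above. The first two coordinates of $\pi$ agree on $H$, so no sum of one or three points of $\sA\cup\sB$ lies in $H$. Divide $\sA\cup\sB$ into congruence classes modulo $H$. By Lemma~\ref{cover},
\begin{equation}\label{classes}
\text{points taken from distinct classes cannot together see all of $\Pi$.}
\end{equation}
Points $a\in\sA$ and $b\in\sB$ are congruent precisely when $a+b+t\in\Pi$. So if a class has $p$ points in one part, then each of its points in the other part sees exactly $p$ points of $\Pi$. A class has at most five points, by Lemma~\ref{tests}(ii) applied to the class together with $\Pi$ and $t$.

Choose a point $u$ seeing as many points of $\Pi$ as possible, say $\mu$, and let $K$ be its class. Then $1\le\mu\le3$. If $\mu=1$, then each class sees at most one point of $\Pi$, and \eqref{classes} fails. So $\mu\geq2$. The class $K$ has at most $\min\{\mu,5-\mu\}\le2$ points in the same part as $u$. Hence a point of $\Pi$ that $u$ does not see lies in at most one triple meeting $K$, and so it is seen from another class. If $\mu=3$, this contradicts \eqref{classes}.

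Thus $\mu=2$. Let $x$ and $y$ be the points of $\Pi$ not seen by $u$. By \eqref{classes}, only one class $K'\neq K$ sees $x$ or $y$. This class sees both, but none of its points does. It follows that $K'$ has two points in each of $\sA$ and $\sB$. The four resulting vectors $a+b+t$ sum to zero, so they are distinct or equal in pairs. In the second case each point of $K'$ would see both $x$ and $y$, so they are distinct. Thus $x$ and $y$ each lie in only one triple meeting $K'$, and so $K$ sees them too. Now $K$ also has two points in each part, giving four distinct points of $\Pi$.

In each of $K$ and $K'$, the two points of $\sA$ divide $\Pi$ into the two pairs that they see, and the two points of $\sB$ give a different division into pairs. There are only three such divisions, so $K$ and $K'$ have one in common. Then a point of $K$ and a point of $K'$ see complementary pairs, contrary to \eqref{classes}.
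\end{proof}

A \emph{block} is a set of nine points, three in each part, that together with $t$ spans a $5$-dimensional space.

\begin{lemma}\label{block}
Every block is a book with two pages.
\end{lemma}

\begin{proof}
Let $H$ be the span of a block and $t$. By Lemma~\ref{tests}(ii), it contains no other points. Let $\{0,\lambda_1,\lambda_2,\lambda_3\}$ be the kernel of $\pi$ on $H$. The block consists of the vectors $f_i+\lambda_j$ for $1\le i,j\le3$, where $f_1,f_2,f_3$ are the vectors missing from the three relevant cosets of this kernel. Put $\delta=f_1+f_2+f_3+t$. If $\delta\neq0$, then the block is a book whose points $a_0,b_0,c_0$ are the $f_i+\delta$. So suppose that $\delta=0$.

Put $f_{3+j}=t+\lambda_j$. The vectors $f_1,\ldots,f_6$ span $H$, and their only dependency is that they sum to zero. The block and $t$ are exactly the ten vectors that are sums of three distinct $f_i$. The non-zero even vectors of $H$ are the fifteen sums of two distinct $f_i$, which we call \emph{duads}. Two distinct duads \emph{meet} if they share a summand.

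We claim that a contraction that is injective on $H$ cannot produce two duads that meet. The ten vectors are invariant under permutations of the $f_i$, so we may take the duads to be $f_1+f_2$ and $f_1+f_3$. Let $\varphi$ be the functional that is $1$ on $f_2,f_3$ and $0$ on the other $f_i$. It is $1$ on both duads and on six of the ten vectors. These eight vectors remain distinct when we contract $f_1+f_2+f_3$, on which $\varphi$ vanishes. They then form $\AG$, which proves the claim.

Call a point of the block \emph{exposed} if it lies in a triple that is not contained in the block. The other two points of such a triple lie outside $H$. Suppose that $x=f_i+\lambda_j$ and $y=f_{i'}+\lambda_{j'}$ are distinct exposed points with $i=i'$ or $j=j'$. Then the duads $x+t=f_i+f_{3+j}$ and $y+t=f_{i'}+f_{3+j'}$ meet. Let $u,w\notin H$ be points seeing $x$ and $y$ respectively. If $u+w\notin H$, then contracting $u$ and $w$ contradicts the claim. If $u+w\in H$, then contracting $u$ produces the even vectors
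\[
x+t,\qquad u+w,\qquad u+w+y+t.
\]
By the claim, they lie in a subspace consisting of $0$ and three duads, no two of which meet. This subspace contains both $x+t$ and $y+t$, a contradiction.

We may therefore renumber the $\lambda_j$ so that every exposed point has the form $f_i+\lambda_i$. Give $f_i+\lambda_j$ the weight $i-j$, and give all points outside the block weight $0$. A triple in the block uses each $i$ and each $j$ once, and all points of any other triple have weight $0$. So this is a weighting, and it contradicts rigidity.
\end{proof}

\subsection{Linked Triples}

A \emph{Pasch configuration} is a set of six points of the form $\tau\cup(\tau+v)$, where $\tau$ is a triple and $v$ is a non-zero vector in the kernel of $\pi$. It contains four triples, any of which can play the role of $\tau$. Any two of these share a point, and each of the six points lies in two of them. Two triples are \emph{linked} if they lie in the first and last terms of a sequence of Pasch configurations in which consecutive terms share a triple. In a book with at least one page, all the triples are linked.

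In the next three lemmas we assume that every point has degree at least two.

\begin{lemma}\label{pair}
Let $\{a,b,c\}$ and $\{a',b',c\}$ be distinct triples that are not linked, where $a,a'\in\sA$ and $c\in\sC$. For each $x\in\{a,b,a',b'\}$, let $c_x\in\sC-\{c\}$ be a point that sees $x$. Then $c+a+a'$ is not a point, and it is the sum of three terms of the list $c_a,c_b,c_{a'},c_{b'}$.
\end{lemma}

\begin{proof}
Put $v=a+a'=b+b'$. If $c+v$ were a point, then the two triples would lie in a Pasch configuration. This proves the first assertion. Suppose that the second fails. Let $\Pi$ be the plane $\{a,b,a',b'\}$, and let $H$ be the span of $\Pi\cup\{t\}$. The vectors of $H$ with image $001$ are $c$ and $c+v$. So no $c_x$ lies in $H$. No three distinct points $c_x$ have their sum in $H$, since $c+v$ is excluded by assumption and $c$ is excluded by Lemma~\ref{sidon}.

Divide $\Pi$ into groups according to the coset $c_x+H$. By Lemma~\ref{cover}, there is a group that is not entirely seen by any one point of its coset. The points $c_x$ for this group are not all equal, so they take two values $c^*$ and $c^*+v$. The group is not $\{a,a'\}$, since otherwise the point $c_a+a+t$ would see both its members. Similarly it is not $\{b,b'\}$. So it contains some $x\in\sA$ and some $y\in\sB$. The five points of the two triples, together with
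\[
c^*,\qquad c^*+v,\qquad c_x+x+t,\qquad c_y+y+t,
\]
now form a block. By Lemma~\ref{block} the two triples are linked, a contradiction.
\end{proof}

\begin{lemma}\label{heavy}
All the triples through a point of degree at least three are linked.
\end{lemma}

\begin{proof}
Let $\{a_i,b_i,c\}$, for $i=1,2,3$, be distinct triples through $c\in\sC$, and suppose first that no two of them are linked. Choose the six points $c_{a_i}$ and $c_{b_i}$ once and for all. For $i<j$, Lemma~\ref{pair} gives
\[
c+a_i+a_j=c_{a_i}+c_{b_i}+c_{a_j}+c_{b_j}+c_{ij}
\]
for some $c_{ij}\in\sC-\{c\}$. Adding the three equations gives $c=c_{12}+c_{13}+c_{23}$. These four points must then be distinct, contrary to Lemma~\ref{sidon}.

Hence $c$ lies in a Pasch configuration. Rename its two triples through $c$ as $\{a_1,b_1,c\}$ and $\{a_2,b_2,c\}$, and let $c'$ be its other point in $\sC$. Then $c'$ sees $a_1,b_1,a_2,b_2$. Suppose that a triple $\{a,b,c\}$ is not linked to these two, and choose $c_a$ and $c_b$. For $i=1,2$, Lemma~\ref{pair} says that $c+a+a_i$ is not a point, and is the sum of three terms of the list $c_a,c_b,c',c'$. It therefore equals $c_a+c_b+c'$ for both values of $i$, which is impossible.
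\end{proof}

\begin{lemma}\label{shared}
At most one triple of a Pasch configuration lies in another Pasch configuration.
\end{lemma}

\begin{proof}
Suppose that two do. We may take them to be $\tau=\{a,b,c\}$ and $\tau'=\{a+v,b+v,c\}$, where $c,c+v\in\sC$. Let the other configurations be $\tau\cup(\tau+w)$ and $\tau'\cup(\tau'+w')$, where $w,w'\notin\{0,v\}$. The points $c+w$ and $c+w'$ together see the plane $\Pi=\{a,b,a+v,b+v\}$, and neither lies in the span $H$ of $\Pi\cup\{t\}$. By Lemma~\ref{cover}, they are distinct and congruent modulo $H$. Hence $w'=w+v$, and $\sC$ contains the plane $c+\spn{v,w}$, contrary to Lemma~\ref{sidon}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{book}]
We use induction on the number of points. Suppose that $\sC=\{c\}$, and let $\{a,b,c\}$ be a triple. The function that is $1$ on $a$, $-1$ on $b$ and $0$ elsewhere is a weighting. So all three parts are singletons, and we have a book with no pages. We may thus assume that every part has at least two points. By rigidity, no point has degree zero.

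Suppose that $x\in\sA$ has degree one. Deleting $x$ leaves a triple system, and each of its weightings extends to $x$. So it is rigid, and by induction it is a book. As $x$ lies in a triple, $x=a_0+v+w$ for some $v,w\in D$. As $x$ is not in the book, $v$ and $w$ are distinct and non-zero. Now $x$, $t$ and the nine points of $\{a_0,b_0,c_0\}+\{0,v,w\}$ contradict Lemma~\ref{tests}(ii). So every point has degree at least two.

Next we show that there is a Pasch configuration. This follows from Lemma~\ref{heavy} unless every point has degree exactly two. In that case, if there are $N$ points then there are $2N/3$ triples. The space of weightings has dimension two, so $2N/3\geq N-2$. Thus $N=6$, and the system is itself a Pasch configuration.

Let $\mathcal{T}$ be the set of triples linked to those of one Pasch configuration. A point covered by $\mathcal{T}$ lies in at least two triples of $\mathcal{T}$, and so by Lemma~\ref{heavy} all the triples through it are in $\mathcal{T}$. Therefore we obtain a weighting by giving weight $1$ to the covered points of $\sA$, weight $-1$ to the covered points of $\sB$, and weight $0$ to all other points. By rigidity, $\mathcal{T}$ covers $\sA$, and so it contains every triple.

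Thus every point lies in a Pasch configuration, and any two Pasch configurations are joined by a sequence in which consecutive terms share a triple. By Lemma~\ref{shared}, one triple $\{a_0,b_0,c_0\}$ lies in all of them. Hence the parts are $a_0+D$, $b_0+D$ and $c_0+D$ for some set $D$ containing $0$. Suppose that $\{v_1,\ldots,v_j\}$ is a minimal dependent subset of $D-\{0\}$, so that $j\geq3$. Contract $c_0$ and the points $c_0+v_i$ for $3<i\le j$. Then $a_0+\{0,v_1,v_2,v_3\}$ and $b_0+\{0,v_1,v_2,v_3\}$ become parallel planes. So $D-\{0\}$ is independent, and the system is a book.
\end{proof}

\section{Cells and ears}\label{ears}

Throughout this section and the next, we suppose for a contradiction that $M\in\cM$ carries a Lehman pair $(A,B)$ of type $(n,r,s)$. We first determine the restriction of $M$ to three rows of $A$, and then examine how other cycles can attach to it.

The cycle $A_1\cup\{t\}$ and the cocycle $B_1\cup\{t\}$ have $k+2$ common elements, so $k$ is even. Fix $e\in V$. The equation $B^TA=J+kI$ says that $e\in A_i\cap B_i$ for exactly $k+1\geq3$ indices $i$, which we take to include $1$, $2$ and $3$. It also says that the sets $A_i-\{e\}$ with $e\in B_i$ partition $V-\{e\}$, as do the sets $B_i-\{e\}$ with $e\in A_i$. For $i=1,2,3$, define
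\begin{gather*}
P_i=A_i-\{e\},\qquad Q_i=B_i-\{e\},\\
X_i=P_i\cap Q_i,\qquad Y_i=P_i-X_i,\qquad Z_i=Q_i-X_i.
\end{gather*}
The $P_i$ are pairwise disjoint, as are the $Q_i$. Moreover $|X_i|=k>0$, and $P_i\cap Q_j=\emptyset$ when $i\ne j$. We write $P,Q,Y,Z$ for the unions over $i$, and we use a superscript $+$ for the addition of $t$ and $e$ to a set. So each $P_i^+$ is a cycle, and each $Q_i^+$ is a cocycle.

The matroid $M^*$ is in $\cM$ and carries $(B,A)$. Every statement below therefore has a \emph{dual}, obtained by exchanging cycles with cocycles, $r$ with $s$, $P$ with $Q$, and $Y$ with $Z$.

\subsection{Cells}

\begin{proposition}\label{cells}
For some $m\geq0$, each $P_i$ has a partition into non-empty sets $P_i^0,\ldots,P_i^m$ such that the cycles of $M$ contained in $P^+$ are spanned by $P_1^+$, $P_2^+$, $P_3^+$ and the sets
\[
S^g=P_1^g\cup P_2^g\cup P_3^g\qquad(1\le g\le m).
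\]
\end{proposition}

\begin{proof}
Take a binary representation of $(M|P^+)^*$. The cycles of $M$ contained in $P^+$ are the supports of the linear functionals. The cycles $P_1^+,P_2^+,P_3^+$ give a map $\pi$ that sends $P_1,P_2,P_3$ to $100,010,001$, and sends both $t$ and $e$ to $111$. If $e\notin B_j$, then $B_j$ has exactly one element in each $P_i$. As $B_j\cup\{t\}$ is a cocycle of $M$, the vectors of these three elements sum to $t$. There is such a $j$, since $B\ne J$. So the sets $\sA,\sB,\sC$ of distinct vectors occurring in $P_1,P_2,P_3$, together with $t$, form a triple system whose matroid is in $\cM$.

We claim that this system is rigid. A weighting gives a vector $w\in\mathbb{R}^V$, where each element of $P$ receives the weight of its vector and all other elements receive $0$. If $e\notin B_j$, then $w(B_j)=0$. If $e\in B_j$ and $j>3$, then $B_j$ is disjoint from $P$, and again $w(B_j)=0$. Put $\gamma_i=w(B_i)/k$ for $i=1,2,3$, and identify sets with their incidence vectors. Then
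\[
w-\gamma_1A_1-\gamma_2A_2-\gamma_3A_3
\]
has the same inner product $-(\gamma_1+\gamma_2+\gamma_3)$ with every row of $B$. As $B$ is non-singular and has constant row sums, this vector is constant. Hence $w$ is constant on each $P_i$, as claimed. By Theorem~\ref{book}, the system is a book.

Suppose that $s=3$. Then $V=P\cup\{e\}$, so our vectors represent $M^*$, and $Q_1$ consists of two elements of $P_1$. Since $Q_1^+$ is a cocycle of $M$, the vector $t+e$ is a sum of two members of $\sA$. It is not zero, because some cycle $A_j\cup\{t\}$ avoids $e$. So we may assume that it is $v_1$ or $v_1+v_2$. In the first case,
\[
\{t,e,a_0,a_0+v_1\}\quad\text{and}\quad\{b_0,b_0+v_1,c_0,c_0+v_1\}
\]
are parallel planes. In the second, $t$, $e$ and the nine points of $\{a_0,b_0,c_0\}+\{0,v_1,v_2\}$ contradict Lemma~\ref{tests}(ii).

So $s\geq4$, and $e\in B_j$ for some $j>3$. The cocycle $B_j\cup\{t\}$ meets $P^+$ in $\{t,e\}$, so $t$ and $e$ have the same vector. The coordinate functionals of the basis $a_0,b_0,c_0,v_1,\ldots,v_m$ now give the required spanning set.
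\end{proof}

We call $P_i^g$ a \emph{cell} of \emph{level} $g$. The set $S^0=\{t,e\}\cup P_1^0\cup P_2^0\cup P_3^0$ is the sum of all the listed cycles, so it too is a cycle. Intersecting the cycles $S^0,\ldots,S^m$ with the cocycle $Q_i^+$ shows that $X_i$ meets every cell in an even number of elements.

\subsection{Ears}

A set \emph{splits} another if it contains some but not all of its elements. A cycle or cocycle is \emph{twisted} if it splits $\{t,e\}$. By Proposition~\ref{cells}, a cycle contained in $P^+$ is not twisted and splits no cell. An \emph{ear} is a cycle $E$ of $M$ such that $E-P^+$ is a circuit of $M/P^+$. Adding a cycle contained in $P^+$ to an ear changes neither the cells that it splits nor whether it is twisted.

\begin{lemma}\label{basic}
Let $K$ be a twisted cycle.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a twisted ear $E$ with $E-P^+\subseteq K$.
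\item If $K$ avoids $Z_i$, then $K$ splits a cell that meets $X_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition $K-P^+$ into circuits of $M/P^+$, and extend each to an ear. The sum of these ears differs from $K$ by a cycle contained in $P^+$, so one of them is twisted. For (ii), $K$ meets $Q_i^+$ evenly, and so it meets $X_i$ oddly. Hence it meets some $X_i\cap P_i^g$ oddly, and this set has even size.
\end{proof}

We need coordinates for the minors that ears produce. Let $E_1,E_2,\ldots$ be twisted ears such that the sets $E_j-P^+$ are distinct fundamental circuits with respect to one basis of $M/P^+$. A single twisted ear always qualifies. The cycles of $M$ contained in $P^+\cup E_1\cup E_2\cup\cdots$ are spanned by
\[
S^0,\ldots,S^m,\qquad P_1\cup P_2,\quad P_1\cup P_3,\qquad E_1,E_2,\ldots.
\]
So the matrix with these rows represents a minor of $M^*$. Write $\sigma_g$ and $p_j$ for the unit vectors of the rows $S^g$ and $E_j$, and let $p(x)$ be the sum of the $p_j$ for which $x\in E_j$. The column of an element $x$ is
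\begin{equation}\label{coords}
\begin{cases}
\sigma_g+\ell_i+p(x), & x\in P_i^g;\\
\sigma_0+p(x), & x\in\{t,e\};\\
p(x), & x\notin P^+.
\end{cases}
\end{equation}
Here $L=\{0,\ell_1,\ell_2,\ell_3\}$ is the $2$-dimensional space corresponding to the rows $P_1\cup P_2$ and $P_1\cup P_3$. When there is only one ear, we write $p$ for $p_1$.

\begin{lemma}\label{level}
Suppose that $m\geq2$. If a twisted ear splits $P_i^g$ and $P_j^h$, where $i\neq j$, then $g=h$.
\end{lemma}

\begin{proof}
Let $E$ be the ear, and suppose that $g\ne h$. We may assume that $g\neq0$ and $i=3$. Let $f=h$ if $h\neq0$, and otherwise let $f$ be any level other than $0$ and $g$. For $l=1,2,3$, choose $y_l\in P_l^0$ and $u_l\in P_l^f$, and let $\theta_l$ be the parity of $|E\cap\{y_l,u_l\}|$. As $E$ splits $P_j^0$ or $P_j^f$, we can make the choices so that $\theta_1\neq\theta_2$. Exchanging the indices $1$ and $2$ if necessary, we have $\theta_2=\theta_3$. By adding $S^f$ to $E$ if necessary, we arrange that $(\theta_1,\theta_2,\theta_3)=(1,0,0)$. By adding some of the cycles $P_l^+$, we also arrange that $E$ contains no $y_l$. Now
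\[
y_l=\sigma_0+\ell_l,\qquad u_1=\sigma_f+\ell_1+p,\qquad u_2=\sigma_f+\ell_2,\qquad u_3=\sigma_f+\ell_3.
\]
One of $t$ and $e$ is $\sigma_0$, so the plane $\sigma_0+L$ is present.

Choose $x\in P_2^g$. As $E$ splits $P_3^g$, there are $x',x''\in P_3^g$ with $x+x'=\ell_1+p$ and $x'+x''=p$. Contracting $u_1$ and $x'$ gives
\[
x''\equiv p,\qquad x\equiv p+\ell_1,\qquad u_3\equiv p+\ell_2,\qquad u_2\equiv p+\ell_3.
\]
These form a plane parallel to $\sigma_0+L$, a contradiction.
\end{proof}

\begin{lemma}\label{three}
No twisted ear splits a cell in each of $P_1$, $P_2$ and $P_3$. Consequently every twisted cycle meets $Z$, and there is a cycle $C$ with $\{t,e\}\subseteq C\subseteq Y^+$.
\end{lemma}

\begin{proof}
Suppose that there is such an ear. If $m=0$, then all eight vectors of $\sigma_0+\spn{\ell_1,\ell_2,p}$ occur in \eqref{coords}, contrary to Lemma~\ref{tests}(i). If $m\geq1$, then there is a level $g\neq0$ such that each of the three split cells has level $0$ or $g$. This is trivial when $m=1$, and otherwise it follows from Lemma~\ref{level}. The six cells of these two levels, together with $t$ and $e$, give at least eleven distinct vectors in $\spn{\sigma_0,\sigma_g,\ell_1,\ell_2,p}$. Each involves exactly one of $\sigma_0$ and $\sigma_g$, contrary to Lemma~\ref{tests}(ii).

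Lemma~\ref{basic} now shows that every twisted cycle meets $Z$. Dually, every twisted cocycle meets $Y$. So $\{t,e\}$ meets every cocycle of $M/Y$ evenly, and is therefore a cycle of $M/Y$. This gives $C$.
\end{proof}

The next lemma uses the cells of $M$ and of $M^*$ together.

\begin{lemma}\label{single}
For each $l\in\{1,2,3\}$, there is a twisted cycle $K_l$ such that $K_l\cap Z$ consists of a single element $z_l\in Z_l$.
\end{lemma}

\begin{proof}
We prove the dual statement. Let $\{i,j,l\}=\{1,2,3\}$. We claim that there are $x_i\in X_i$, $x_j\in X_j$ and $y\in P_l$ whose levels, in some order, are $g,g,0$, where possibly $g=0$. If $m\le1$, then any $x_i$ and $x_j$ can be completed in this way.

Suppose that $m\geq2$. By the dual of Proposition~\ref{cells}, the cocycles contained in $Q^+$ that avoid $Q_l$ are spanned by $Q_i^+$ and $Q_j^+$. Indeed, avoiding the cell of level $0$ in $Q_l$ excludes the generator $Q_l^+$, and avoiding the other cells of $Q_l$ then excludes the remaining generators. So every non-empty cocycle of this kind meets $X_i\cup X_j$. It follows that $\{t,e\}$ is not a cocycle of $M\backslash(Z_i\cup Z_j)$, and hence some twisted cycle avoids $Z_i\cup Z_j$. By Lemma~\ref{basic}, some twisted ear splits a cell meeting $X_i$ and a cell meeting $X_j$. By Lemma~\ref{level} these cells have the same level, and the claim follows on taking $y\in P_l^0$.

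The set $\{t,x_i,x_j,y\}$ meets every generator in Proposition~\ref{cells} evenly. So it is a cocycle of $M|P^+$, and thus equals $D\cap P^+$ for a cocycle $D$ of $M$. This cocycle is twisted, so it meets $Y$ by the dual of Lemma~\ref{three}. Hence $y\in Y_l$ and $D\cap Y=\{y\}$.
\end{proof}

\section{The excluded minors}\label{finish}

We now attach three ears at once, and show that they always produce two parallel planes. In this section $\{i,j,l\}$ always denotes $\{1,2,3\}$.

\begin{proof}[Proof of Theorem~\ref{carry}]
We keep the assumptions and notation of Section~\ref{ears}. Put $W=V-(P\cup Q\cup\{e\})$. By Lemma~\ref{single}, the set $W$ spans $z_1$, $z_2$ and $z_3$ in $M/P^+$. Fix a maximal independent subset of $W$ in $M/P^+$, and extend the fundamental circuit of $z_l$ to an ear $E_l$. Then $E_l\cap Z=\{z_l\}$. The cycle $E_l+K_l$ avoids $Z$, so it is not twisted, and hence $E_l$ is twisted. By Lemma~\ref{basic}, $E_l$ splits a cell meeting $X_i$ and a cell meeting $X_j$. We fix two such cells and call them the \emph{ends} of $E_l$. By Lemma~\ref{three}, $E_l$ splits no cell of $P_l$.

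We claim that the two ends of $E_l$ may be assumed to have a common level $g_l\neq0$. The cycle $C$ of Lemma~\ref{three} consists of $t$, $e$ and some cells, and it contains no cell that meets any $X_i$. Write
\[
C=\varepsilon_1P_1^++\varepsilon_2P_2^++\varepsilon_3P_3^++\sum_{g\in G}S^g,
\]
where $G\subseteq\{1,\ldots,m\}$ and $\varepsilon_1+\varepsilon_2+\varepsilon_3=1$ in $\F_2$. As $C$ contains no $P_i$, the set $G$ is non-empty, so $m\geq1$. If $m=1$, then $C$ contains exactly one cell of each $P_i$. We rename the cells so that these three have level $0$, which preserves the conclusion of Proposition~\ref{cells}. Then every end has level $1$. If $m\geq2$, then the ends of $E_l$ have a common level by Lemma~\ref{level}. Neither lies in $C$, so $\varepsilon_i=\varepsilon_j$. Hence $\varepsilon_1=\varepsilon_2=\varepsilon_3=1$, and $C$ contains all the cells of level $0$. This proves the claim.

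We use the coordinates \eqref{coords} for $E_1,E_2,E_3$. Choose $y_i\in P_i^0$, and add cycles $P_i^+$ to the ears so that no ear contains any $y_i$. Put $R=\spn{p_1,p_2,p_3}$ and $q=p_1+p_2+p_3$. For some $\rho\in R$ we have
\[
t=\sigma_0+\rho,\qquad e=\sigma_0+\rho+q,\qquad y_i=\sigma_0+\ell_i,\qquad z_i=p_i.
\]

Suppose first that the levels $g_l$ are not all equal, say $g_1\neq g_2$. Then $m\geq2$. By Lemma~\ref{level}, $E_1$ splits no cell of level $g_2$, and $E_2$ splits no cell of level $g_1$. Contract $t$, $e$, $y_3$ and $z_3$. Then $p_3\equiv0$ and $p_1\equiv p_2$, and $\ell_3$ becomes $0$ or $p_1$. The quotient has basis $\sigma_1,\ldots,\sigma_m,\ell_1,p_1$. Each of the ends $P_2^{g_1}$ and $P_3^{g_1}$ of $E_1$ contains two vectors differing by $p_1$, so together they fill the plane $\sigma_{g_1}+\spn{\ell_1,p_1}$. In the same way, the ends $P_1^{g_2}$ and $P_3^{g_2}$ of $E_2$ fill the parallel plane $\sigma_{g_2}+\spn{\ell_1,p_1}$. This contradicts Lemma~\ref{tests}.

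So all the ends have one level $g\neq0$, and we write $\sigma=\sigma_g$. The cell $P_i^g$ is split by $E_j$ and by $E_l$, but not by $E_i$. It contains a pair of elements that is split by both $E_j$ and $E_l$. To see this, take a pair split by $E_j$. If $E_l$ does not split it, take a third element that $E_l$ separates from both, and pair it with the one from which $E_j$ separates it. Thus, writing $d_i=p_j+p_l$, there is a coset $R_i$ of $\{0,d_i\}$ in $R$ such that both vectors of
\[
\sigma+\ell_i+R_i
\]
are elements. Let $R_0=\{0,d_1,d_2,d_3\}$. Each $R_i$ lies in one of the two cosets of $R_0$ in $R$. By changing the basis vector $\sigma$, we may translate $R_1,R_2,R_3$ by a common vector of $R$.

\medskip\noindent
\textbf{Case 1}: $R_1,R_2,R_3$ do not all lie in the same coset of $R_0$.

We may assume that $R_1$ and $R_3$ lie in different cosets. As $d_1$ and $d_3$ span $R_0$, we can choose $\alpha_1\in R_1$ and $\alpha_3\in R_3$ with $\alpha_1+\alpha_3=q$. As $d_2\notin\{0,q\}$, we can then choose $\alpha_2\in R_2$ so that $\beta=\alpha_2+\alpha_3$ is neither $\rho$ nor $\rho+q$. Contract the three elements $\sigma+\ell_i+\alpha_i$. Then $\ell_1\equiv\beta$ and $\ell_3\equiv\beta+q$, while $\sigma_0,p_1,p_2,p_3$ remain independent. So $t,e,y_1,y_3$ form a coset of the subspace $L'=\spn{q,\rho+\beta}$. The other element of $\sigma+\ell_i+R_i$ becomes $d_i$, and $z_i=p_i$. Hence every vector of $R-\{0,q\}$ is present, and this includes the parallel plane $R-L'$.

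\medskip
In the remaining cases we translate so that $R_1,R_2,R_3\subseteq R_0$. They are then three lines of the affine plane $R_0$, one in each direction. If they have a common point, they cover $R_0$. Otherwise they form a triangle and miss exactly one point. From here on we use only the displayed vectors, so we may exchange the names of $t$ and $e$ to ensure that $\rho\in R_0$.

\medskip\noindent
\textbf{Case 2}: The three lines have a common point, or $\rho\neq0$.

If the lines have a common point, choose $l$ so that $\rho\in\{0,d_l\}$. Otherwise choose $l$ so that $\rho\notin\{0,d_l\}$. In both cases $R_i$, $R_j$ and $R_l+\rho$ have a common point, and so they cover $R_0$. Contract $t$, $y_i$ and $y_j$. Then $\sigma_0\equiv\ell_i\equiv\ell_j\equiv\rho$ and $\ell_l\equiv0$, while $\sigma,p_1,p_2,p_3$ remain independent. The six chosen elements of level $g$ become
\[
\sigma+\rho+\bigl(R_i\cup R_j\cup(R_l+\rho)\bigr)=\sigma+R_0.
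\]
The elements $e,z_1,z_2,z_3$ become the parallel plane $q+R_0$.

\medskip\noindent
\textbf{Case 3}: The three lines form a triangle, and $\rho=0$.

Translate so that the point missed by the triangle is $0$. Then $R_i=\{d_j,d_l\}$. Contract $e$, $y_1$ and $z_1$. Then $p_1\equiv0$ and $\sigma_0\equiv\ell_1\equiv d_1$, while $\sigma,\ell_2,p_2,p_3$ remain independent. The elements $y_2,y_3,z_2,z_3$ become the plane $\Pi=\{\ell_3,\ell_2,d_3,d_2\}$. Among the elements of level $g$ are
\begin{align*}
\sigma+\ell_1+d_2&\equiv\sigma+d_3, & \sigma+\ell_2+d_1&\equiv\sigma+\ell_3,\\
\sigma+\ell_1+d_3&\equiv\sigma+d_2, & \sigma+\ell_3+d_1&\equiv\sigma+\ell_2,
\end{align*}
and these form the parallel plane $\sigma+\Pi$.

\medskip
Every case contradicts Lemma~\ref{tests}. So no matroid in $\cM$ carries a Lehman pair.
\end{proof}

\section{Biaffine planes}\label{biaffine}

In this section we construct the Lehman matrices promised in the introduction. A \emph{biaffine plane} is an affine plane with one parallel class of lines removed. The block form below is suggested by the description of the Hoffman--Singleton and McKay--Miller--\v{S}ir\'a\v{n} graphs as incidence graphs of biaffine planes with some edges added (see Hafner \cite{Haf}).

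\begin{proposition}\label{family}
For every prime power $q$, there is a Lehman pair of type $(2q^2,q+1,2q-1)$ with $k=q-1$.
\end{proposition}

\begin{proof}
Let $N$ be the $q^2\times q^2$ matrix whose entry in row $(x,y)\in\F_q^2$ and column $(a,b)\in\F_q^2$ is $1$ if $y=ax+b$, and $0$ otherwise. Let $K$ be the $(0,1)$-matrix of the same size that has a $1$ precisely where the two indices have the same first coordinate. Two distinct points lie on one non-vertical line if their first coordinates differ, and on none otherwise. Each point lies on exactly one line of each slope. These facts and their duals give
\[
NN^T=N^TN=qI+J-K,\qquad NK=N^TK=J.
\]
Define the symmetric $(0,1)$-matrices
\[
A=\begin{bmatrix}I&N\\N^T&I\end{bmatrix},\qquad
B=\begin{bmatrix}K-I&N\\N^T&K-I\end{bmatrix}.
\]
Their row sums are $q+1$ and $2q-1$, and
\[
AB^T=\begin{bmatrix}K-I+NN^T&NK\\N^TK&N^TN+K-I\end{bmatrix}=J+(q-1)I.\qedhere
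\]
\end{proof}

When $q\geq3$ these pairs have $k>1$, and they are not incidence matrices of projective planes because their order is even. When $q$ is odd, the binary matroid whose cycle space is spanned by the sets $A_i\cup\{t\}$ carries $(A,B)$, so Theorem~\ref{carry} applies to it.

\section{Open Problems}\label{open}

The most important remaining problem is Seymour's $f$-flowing conjecture.

\begin{question}
Are the lines of the Fano plane, the odd circuits of $K_5$, and the blocker of the latter the only minimally nonideal binary clutters?
\end{question}

By Theorem~\ref{main}, the matroid of any further example contains $\AG$, $T_{11}$ or $T_{11}^*$. Our proof gives no control over the position of $t$, which is often deleted or contracted. On the other hand, the rigidity established in Proposition~\ref{cells} holds for every binary matroid carrying a Lehman pair. A natural first step would therefore be to classify the rigid triple systems whose matroids are $t$-flowing.

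\begin{question}
In a $1$-flowing matroid with integer capacities, is there always a maximum flow that is half-integral?
\end{question}

Geelen and Guenin \cite{GG} proved the corresponding statement for ideal clutters of odd circuits in signed graphs. Their proof also uses three circuits through a common element, but these do not come from a Lehman pair, so an extension of our argument would need another source of rigidity.

\begin{question}
Is there a fixed $k\geq2$ for which there are infinitely many Lehman pairs?
\end{question}

Both for projective planes and for the pairs of Proposition~\ref{family}, the order is quadratic in $k$. We do not know whether $n$ is bounded when $k=2$.

\end{document}
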